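\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry,hyperref,microtype}

\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\vg}{\nabla^{\mathrm v}}
\newcommand{\hg}{\nabla^{\mathrm h}}
\newcommand{\tg}{\widetilde\nabla}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

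\title[The Simon conjecture in all dimensions]{The Simon conjecture in all dimensions and spectral gaps under curvature pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the higher-dimensional Simon conjecture posed by Ding, Ge, and Li, in every dimension and for every gap: a closed minimal $n$-submanifold of a unit sphere whose sectional curvature lies between two consecutive values of $n/[r(r+n-1)]$ has constant curvature. No symmetry is assumed. The result follows from an intrinsic theorem. If a closed $n$-manifold satisfies $0<a\leq\sec\leq b$, then its Laplace spectrum lies in the union of the intervals $[ak(k+n-1),bk(k+n-1)]$, with rigidity at the ends of the gaps. The proof carries an eigenfunction up a weighted ladder of trace-free symmetric tensors and controls the error terms, which have no counterpart on surfaces, by a discrete inequality of Hardy type. We also obtain the gap theorem for submanifolds with parallel mean curvature vector.
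\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Round spheres can be minimally immersed in a unit sphere only at a discrete set of scales. For a fixed dimension $n\geq2$, put
\begin{equation*}
	\mu_k=k(k+n-1)\quad(k\geq0),\qquad\kappa_k=\frac{n}{\mu_k}\quad(k\geq1).
\end{equation*}
The $\mu_k$ are the eigenvalues of the unit sphere $\Sph^n$. By Takahashi's theorem \cite{Takahashi}, a round $n$-sphere has an isometric minimal immersion into some $\Sph^N$ exactly when its curvature is one of the $\kappa_k$. These immersions were studied by Calabi \cite{Calabi} for $n=2$ and by do Carmo and Wallach \cite{doCarmoWallach} in general. All manifolds in this paper are smooth and connected.

In 1980, U. Simon conjectured that a closed minimal surface in $\Sph^N$ with Gaussian curvature in $[\kappa_{r+1},\kappa_r]$ has constant curvature. The cases $r=1,2$ were settled in \cite{BKSS,KozlowskiSimon}. Recently Ding, Ge, and Li \cite[Theorem 1.2]{DGL} proved the conjecture for all $r$, using the line-bundle ladder of Lin, Wang, and Xu \cite{LinWangXu}. For $n\geq3$ they treated rotationally symmetric metrics on $S^n$, where the lower bound is needed only for the Ricci curvature \cite[Theorem 1.5]{DGL}, and they proposed the following statement for general metrics.

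\begin{conjecture}[{\cite[Conjecture 6.4]{DGL}}]\label{conj:simon}
	Let $n\geq3$ and $r\geq1$. If a minimal immersion $(S^n,g)\to\Sph^N$ satisfies $\kappa_{r+1}\leq\sec_g\leq\kappa_r$, then $\sec_g\equiv\kappa_r$ or $\sec_g\equiv\kappa_{r+1}$.
\end{conjecture}

The case $r=1$ is due to Itoh \cite{Itoh1975,Itoh1978}, who needed only the lower bound. To our knowledge, no case with $n\geq3$ and $r\geq2$ was known. Our first result proves Conjecture \ref{conj:simon}, with no assumption on the topology of the domain.

\begin{theorem}\label{thm:main}
	Let $n\geq2$ and $r\geq1$, and let $x\colon(M^n,g)\to\Sph^N$ be an isometric minimal immersion of a closed manifold. Suppose that
	\begin{equation*}
		\frac{n}{(r+1)(r+n)}\leq\sec_g\leq\frac{n}{r(r+n-1)}.
	\end{equation*}
	Then $\sec_g\equiv\kappa_k$ with $k=r$ or $k=r+1$. Moreover, the components of $x$ lift to spherical harmonics of degree $k$ on the universal cover of $M$.
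\end{theorem}

For $n=2$ this is the theorem of Ding, Ge, and Li. As in their work, the immersion enters only through the fact that $n$ is an eigenvalue of the Laplacian. Theorem \ref{thm:main} is therefore a consequence of the following intrinsic result.

\begin{theorem}\label{thm:spectral}
	Let $(M^n,g)$ be a closed Riemannian manifold with $n\geq2$.
	\begin{enumerate}
		\item\label{item:rigid} Let $\lambda>0$ be an eigenvalue of $-\Delta_g$ and let $r\geq1$. If
		\begin{equation*}
			\frac{\lambda}{\mu_{r+1}}\leq\sec_g\leq\frac{\lambda}{\mu_r},
		\end{equation*}
		then $\sec_g\equiv\lambda/\mu_r$ or $\sec_g\equiv\lambda/\mu_{r+1}$.
		\item\label{item:bands} If $0<a\leq\sec_g\leq b$, then
		\begin{equation*}
			\Spec(-\Delta_g)\subset\bigcup_{k\geq0}[a\mu_k,b\mu_k].
		\end{equation*}
	\end{enumerate}
\end{theorem}

The set in \eqref{item:bands} is optimal, since each of its points is an eigenvalue of a round sphere with curvature in $[a,b]$. The gap $(0,a\mu_1)$ is Lichnerowicz's estimate \cite{Lichnerowicz}, and the case $n=2$ follows from \cite{LinWangXu,DGL}. Gaps near the bottom of the spectrum of Einstein manifolds were studied by Simon \cite{SimonEinstein} and by Guan and Guo \cite{GuanGuo}.

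The idea of climbing a ladder of first-order operators comes from \cite{LinWangXu}. In higher dimensions we use the raising operators on trace-free symmetric tensors of Guillemin and Kazhdan \cite{GuilleminKazhdan} and the localized Pestov identity \cite{PSU,CLMS}. Two features of the surface case are then lost. The kernels of the raising operators are no longer determined by the topology, so the eigenvalue count of \cite{LinWangXu} is unavailable. Also, the covariant derivative of a symmetric tensor has a third component, which puts an extra term into every step of the ladder.

We therefore follow a single eigenfunction. At each level we split the current tensor into two parts, one to be compared with each curvature bound, and we choose the next tensor so that nothing is lost at either bound. The third component vanishes at the first level, and afterwards it is produced only by the nonconstant part of the curvature. A discrete Hardy-type inequality shows that its total effect is absorbed by the curvature defect, for all $n$ and $r$.

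The same theorem applies to submanifolds with parallel mean curvature vector $\mathbf H=\frac1n\operatorname{tr}_gA$, where $A$ is the second fundamental form. The case $n=2$ is \cite[Theorem 1.4]{DGL}.

\begin{theorem}\label{thm:pmc}
	Let $n\geq3$ and $r\geq1$, and let $x\colon(M^n,g)\to\Sph^N$ be an isometric immersion of a closed manifold with parallel mean curvature vector. Put $\tau=1+|\mathbf H|^2$. If
	\begin{equation*}
		\tau\kappa_{r+1}\leq\sec_g\leq\tau\kappa_r,
	\end{equation*}
	then $\sec_g\equiv\tau\kappa_r$ or $\sec_g\equiv\tau\kappa_{r+1}$. Moreover, $x$ is minimal in a totally umbilic sphere of curvature $\tau$ in $\Sph^N$.
\end{theorem}

Theorem \ref{thm:spectral} locates the eigenvalues but does not count them, and Theorem \ref{thm:main} does not contain the Ricci version proved in \cite{DGL} under rotational symmetry. Remarks \ref{rem:adjacent} and \ref{rem:ricci} show that two adjacent intervals cannot be merged in Theorem \ref{thm:main}, and that a Ricci lower bound does not suffice in Theorem \ref{thm:spectral}.

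\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim} and \ref{sec:ladder}, $(M,g)$ is closed and $n\geq3$. All functions are real. Our conventions are $\Delta_g=\operatorname{div}\nabla$ and $R(Y,W)=\nabla_Y\nabla_W-\nabla_W\nabla_Y-\nabla_{[Y,W]}$.

Let $SM$ be the unit tangent bundle with its Liouville measure, normalized so that each fiber has measure one. Let $\mathcal E$ be the space of smooth maps $W$ that assign to each $v\in SM$ a tangent vector $W(v)\perp v$ at the same base point. On $C^\infty(SM)$ and $\mathcal E$, the symbols $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ refer to $L^2(SM)$. The geodesic vector field $X$ acts on functions, and on $\mathcal E$ by covariant differentiation along geodesics. Both actions are skew-symmetric. We write $\vg,\hg\colon C^\infty(SM)\to\mathcal E$ for the vertical gradient and for the part of the horizontal gradient orthogonal to $v$. The Jacobi operator
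\begin{equation*}
	(JW)(v)=R(W(v),v)v
\end{equation*}
is symmetric on $\mathcal E$, and $a\leq\sec_g\leq b$ means that $a\leq J\leq b$ pointwise.

\begin{lemma}[{\cite[Lemma 2.1]{PSU}}]\label{lem:commutators}
	On $C^\infty(SM)$,
	\begin{equation}\label{eq:commutators}
		X\vg=\vg X-\hg,\qquad X\hg-\hg X=J\vg.
	\end{equation}
\end{lemma}

For $m\geq0$, set
\begin{equation*}
	\ell_m=m(m+n-2),\qquad s_m=2m+n-2,\qquad\nu_m=(m+1)(m+n-2).
\end{equation*}
For $m\geq1$ we have $\mu_m-\mu_{m-1}=\nu_m-\nu_{m-1}=s_m$, and we put $\varepsilon_m=s_m/(\nu_{m-1}\nu_m)$.

Let $\Omega_m\subset C^\infty(SM)$ consist of the functions that are spherical harmonics of degree $m$ on every fiber. These correspond to trace-free symmetric $m$-tensors. The spaces $\Omega_m$ are mutually orthogonal, and
\begin{equation}\label{eq:vertical}
	\ip{\vg T}{\vg S}=\ell_m\ip TS\qquad(T\in\Omega_m,\ S\in C^\infty(SM)).
\end{equation}
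One has $X=X_++X_-$, where $X_\pm\colon\Omega_m\to\Omega_{m\pm1}$ and $X_+^*=-X_-$. The operator $X_+$ has injective principal symbol. See \cite{GuilleminKazhdan,PSU} for these facts.

Let $\Lambda_m\subset\mathcal E$ consist of those $W$ whose components in an orthonormal frame of $M$ are spherical harmonics of degree $m$ in $v$. The spaces $\Lambda_m$ are mutually orthogonal. Extend the components $W_i$ of $W\in\Lambda_m$ to homogeneous harmonic polynomials, and write $\partial_i=\partial/\partial v_i$. Applying the Euclidean Laplacian to $\sum v_iW_i=0$ gives $\sum\partial_iW_i=0$. Thus $W$ is divergence-free on each fiber, and
\begin{equation}\label{eq:orthogonal}
	\Lambda_m\perp\vg C^\infty(SM).
\end{equation}

The next decomposition is known \cite{PSU,CLMS}. We give the proof because we need to know the degree of the last term.

\begin{lemma}\label{lem:decomposition}
	For $m\geq1$ and $T\in\Omega_m$, there is $ZT\in\Lambda_m$ such that
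	\begin{equation}\label{eq:decomposition}
		\hg T=\frac{\vg X_+T}{m+1}-\frac{\vg X_-T}{m+n-3}+ZT.
	\end{equation}
	For $f\in\Omega_0$, one has $\hg f=\vg Xf$ and $Z(Xf)=0$.
\end{lemma}
\begin{proof}
	Regard $T$ and $Y_\pm=X_\pm T$ as homogeneous harmonic polynomials in $v$. In a local orthonormal frame $e_i$, the covariant derivatives $\nabla_{e_i}T$ are harmonic of degree $m$, and $\sum v_i\nabla_{e_i}T=Y_++|v|^2Y_-$. The polynomials
	\begin{equation*}
		W_i=\nabla_{e_i}T-\frac{\partial_iY_+}{m+1}-\frac{(2m+n-4)v_iY_--|v|^2\partial_iY_-}{m+n-3}
	\end{equation*}
	are harmonic of degree $m$, and Euler's identity gives $\sum v_iW_i=0$. Hence $ZT=\sum W_ie_i$ belongs to $\Lambda_m$. Taking components orthogonal to $v$ on $SM$ gives \eqref{eq:decomposition}.

	For $f\in\Omega_0$ we have $\vg f=0$, so \eqref{eq:commutators} gives $\hg f=\vg Xf$ and
	\begin{equation*}
		\hg Xf=X\hg f=X\vg Xf=\vg X^2f-\hg Xf.
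	\end{equation*}
	Thus $\hg Xf$ is a vertical gradient, and $Z(Xf)=0$ by \eqref{eq:orthogonal}.
\end{proof}

\section{The tensor ladder and its curvature terms}\label{sec:ladder}

We normalize the operators on $\Omega_m$ by
\begin{equation*}
	D=\sqrt{\frac{s_ms_{m+1}}{\nu_m}}\,X_+,\qquad\tZ=\sqrt{(m+1)(m+n-3)}\,Z,\qquad\tg=\frac{\vg}{\sqrt{\ell_m}},
\end{equation*}
where the last two are used only for $m\geq1$. Let $D^*\colon\Omega_{m+1}\to\Omega_m$ be the formal adjoint of $D$. Then $D^*D$ is nonnegative and elliptic on each $\Omega_m$, and $\tg$ preserves the $L^2$ norm. On $\Omega_0$ we have $D=\sqrt n\,X$ and $D^*D=-\Delta_g$.

The first identity is the localized Pestov identity in this normalization.

\begin{lemma}[{\cite[Section 2.2]{CLMS}}]\label{lem:pestov}
	For $m\geq1$ and $T\in\Omega_m$,
	\begin{equation}\label{eq:pestov}
		\|D^*T\|^2=\|DT\|^2+s_m\ip{J\tg T}{\tg T}-\varepsilon_m\|\tZ T\|^2.
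	\end{equation}
\end{lemma}
\begin{proof}
	By \eqref{eq:commutators} and the skew-symmetry of $X$,
	\begin{equation*}
		\ip{J\vg T}{\vg T}=\|\hg T\|^2-\ip{\hg T}{\vg XT}-\ip{\hg XT}{\vg T}.
	\end{equation*}
	Lemma \ref{lem:decomposition}, \eqref{eq:vertical}, and \eqref{eq:orthogonal} give
	\begin{align*}
		\|\hg T\|^2&=\frac{m+n-1}{m+1}\|X_+T\|^2+\frac{m-1}{m+n-3}\|X_-T\|^2+\|ZT\|^2,\\
		\ip{\hg T}{\vg XT}&=(m+n-1)\|X_+T\|^2-(m-1)\|X_-T\|^2,\\
		\ip{\hg XT}{\vg T}&=m\|X_+T\|^2-(m+n-2)\|X_-T\|^2.
	\end{align*}
	Therefore
	\begin{align*}
		\ip{J\vg T}{\vg T}&=\frac{(m+n-2)s_{m-1}}{m+n-3}\|X_-T\|^2-\frac{ms_{m+1}}{m+1}\|X_+T\|^2+\|ZT\|^2\\
		&=\frac{\ell_m}{s_m}\left(\|D^*T\|^2-\|DT\|^2\right)+\|ZT\|^2.
	\end{align*}
	Multiply by $s_m/\ell_m$ and use $\ell_m(m+1)(m+n-3)=\nu_{m-1}\nu_m$.
\end{proof}

The second identity describes how $\tZ$ passes from one level to the next. Its error terms involve no derivative of the curvature.

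\begin{lemma}\label{lem:transport}
	For $m\geq1$, $\psi\in\Omega_m$, and $S\in\Omega_{m+1}$,
	\begin{equation}\label{eq:transport}
		\ip{\tZ D\psi}{\tZ S}=\ip{\tZ\psi}{\tZ D^*S}-c_m\ip{J\tg\psi}{\tZ S}-c_m'\ip{J\tg S}{\tZ\psi},
	\end{equation}
	where $c_m,c_m'>0$ are given by
	\begin{equation}\label{eq:c}
		c_m^2=s_m\mu_m\varepsilon_{m+1}\nu_m^2,\qquad(c_m')^2=s_{m+1}\mu_m\varepsilon_m\nu_m^2.
	\end{equation}
\end{lemma}
\begin{proof}
	Let $W\in\Lambda_k$ with $k\geq1$, and let $Y\in\Omega_j$. By \eqref{eq:commutators}, \eqref{eq:orthogonal}, and Lemma \ref{lem:decomposition},
	\begin{equation*}
		\ip{\hg Y}{W}=-\ip{X\vg Y}{W}=\begin{cases}\ip{ZY}{W},&j=k,\\0,&j\neq k.\end{cases}
	\end{equation*}
	Apply the second identity in \eqref{eq:commutators} to $\psi$, pair it with $ZS$, and expand $\hg\psi$ by \eqref{eq:decomposition}. Then do the same with the roles of $\psi$ and $S$ exchanged. This gives
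	\begin{align*}
		\ip{XZ\psi}{ZS}-\frac{m+2}{m+1}\ip{ZX_+\psi}{ZS}&=\ip{J\vg\psi}{ZS},\\
		\ip{XZS}{Z\psi}-\frac{m+n-3}{m+n-2}\ip{ZX_-S}{Z\psi}&=\ip{J\vg S}{Z\psi}.
	\end{align*}
	The first terms cancel when the two equations are added. Multiplying the sum by $\sqrt{\nu_ms_ms_{m+1}}$ and using $X_-=-X_+^*$, we obtain
	\begin{equation*}
		\ip{\tZ\psi}{\tZ D^*S}-\ip{\tZ D\psi}{\tZ S}=\sqrt{\nu_ms_ms_{m+1}}\left(\ip{J\vg\psi}{ZS}+\ip{J\vg S}{Z\psi}\right).
	\end{equation*}
	This is \eqref{eq:transport} with
	\begin{equation*}
		c_m^2=\nu_ms_ms_{m+1}\frac{m}{m+2},\qquad(c_m')^2=\nu_ms_ms_{m+1}\frac{m+n-1}{m+n-3}.
	\end{equation*}
	The two fractions equal $\mu_m/\nu_{m+1}$ and $\mu_m/\nu_{m-1}$, which proves \eqref{eq:c}.
\end{proof}

Suppose now that $a\leq\sec_g\leq b$, and put $\delta=b-a$. For $T\in\Omega_m$ with $m\geq1$, define the nonnegative curvature defects
\begin{equation*}
	\mathcal A[T]=\ip{(J-a)\tg T}{\tg T},\qquad\mathcal B[T]=\ip{(b-J)\tg T}{\tg T}.
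\end{equation*}
They control both kinds of error term in \eqref{eq:transport} at the same time.

\begin{lemma}\label{lem:defect}
	Let $m\geq1$, $0<\alpha\leq\beta$, $U,V\in\Omega_m$, and $W_\pm\in\Lambda_{m\pm1}$. Then
	\begin{multline*}
		2\ip{J\tg(U+V)}{W_-}+2\ip{J\tg(\alpha U+\beta V)}{W_+}\\
		\leq\alpha\mathcal A[U]+\beta\mathcal B[V]+\delta\left(\alpha^{-1}\|W_-\|^2+\beta\|W_+\|^2\right).
	\end{multline*}
\end{lemma}
\begin{proof}
	Put $Y=W_-+\alpha W_+$ and $Y'=W_-+\beta W_+$. By \eqref{eq:orthogonal}, the left side equals
	\begin{equation*}
		2\ip{(J-a)\tg U}{Y}-2\ip{(b-J)\tg V}{Y'}.
	\end{equation*}
	Since $J-a$ and $b-J$ are nonnegative, this is at most
	\begin{equation*}
		\alpha\mathcal A[U]+\beta\mathcal B[V]+\alpha^{-1}\ip{(J-a)Y}{Y}+\beta^{-1}\ip{(b-J)Y'}{Y'}.
	\end{equation*}
	Expand the last two terms. The mixed terms add up to $2\delta\ip{W_-}{W_+}=0$. The remaining ones are bounded using
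	\begin{equation*}
		\alpha^{-1}(J-a)+\beta^{-1}(b-J)\leq\alpha^{-1}\delta,\qquad\alpha(J-a)+\beta(b-J)\leq\beta\delta.\qedhere
	\end{equation*}
\end{proof}

\section{Proof of Theorem \ref{thm:spectral}}\label{sec:spectral}

Until the end of Proposition \ref{prop:splitting}, we assume that $n\geq3$, that $-\Delta_gf=\lambda f$ with $\lambda>0$ and $f\not\equiv0$, and that
\begin{equation*}
	a\leq\sec_g\leq b,\qquad\text{where}\quad a=\frac\lambda{\mu_{r+1}},\quad b=\frac\lambda{\mu_r},\quad r\geq1.
\end{equation*}
Put $\delta=b-a$ and
\begin{equation*}
	p_m=\lambda-b\mu_m,\qquad q_m=\lambda-a\mu_m.
\end{equation*}
Thus $q_m-p_m=\delta\mu_m$, $p_m>0$ for $m<r$, $q_m>0$ for $m\leq r$, and $p_r=q_{r+1}=0$. Define positive weights by $\alpha_1=\beta_1=1$ and
\begin{equation}\label{eq:weights}
	\alpha_{m+1}=\frac1{q_m\alpha_m}\quad(1\leq m\leq r),\qquad\beta_{m+1}=\frac1{p_m\beta_m}\quad(1\leq m\leq r-1).
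\end{equation}
It is convenient to set $\beta_{r+1}=\alpha_{r+1}$. For $1\leq m\leq r$, let $w_{m+1}=q_m\alpha_m-p_m\beta_m$. Then
\begin{equation}\label{eq:w}
	w_m=\frac1{\alpha_m}-\frac1{\beta_m}\quad(2\leq m\leq r),\qquad w_{r+1}=\frac1{\alpha_{r+1}}.
\end{equation}

\begin{lemma}\label{lem:weights}
	For $1\leq m\leq r$ we have $w_{m+1}>0$, and the numbers
	\begin{equation}\label{eq:h}
		h_m=\frac{\delta\mu_m\beta_m}{w_{m+1}}=1+\frac{q_m(\beta_m-\alpha_m)}{w_{m+1}}
	\end{equation}
	satisfy $h_1=1$ and $1\leq h_m\leq2$. In particular, $\alpha_m<\beta_m$ for $2\leq m\leq r$.
\end{lemma}
\begin{proof}
	Put $z_m=h_m-1$ and $P_m=\lambda/\mu_m$, so that $p_m=\mu_m(P_m-b)$ and $q_m=\mu_m(P_m-a)$. Clearly $w_2>0$ and $z_1=0$. Suppose that $m\leq r-1$, $w_{m+1}>0$, and $z_m\geq0$. By \eqref{eq:weights}--\eqref{eq:h},
	\begin{equation*}
		\frac{\beta_{m+1}-\alpha_{m+1}}{\alpha_{m+1}}=\frac{w_{m+1}}{p_m\beta_m}=\frac{\delta}{(P_m-b)h_m}>0.
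	\end{equation*}
	Consequently,
	\begin{equation*}
		\frac{w_{m+2}}{\beta_{m+1}-\alpha_{m+1}}=\frac{\delta\mu_{m+1}\alpha_{m+1}}{\beta_{m+1}-\alpha_{m+1}}-p_{m+1}=\mu_{m+1}\bigl((P_m-b)z_m+P_m-P_{m+1}\bigr)>0,
	\end{equation*}
	and
	\begin{equation}\label{eq:z}
		z_{m+1}=\frac{P_{m+1}-a}{(P_m-b)z_m+P_m-P_{m+1}}>0.
	\end{equation}
	By induction, it remains only to prove that $z_m\leq1$.

	If $r\geq2$, then $z_2\leq1$ because $P_1\geq2P_2$. We claim that $z_{m-1}\leq1$ implies $z_{m+1}\leq1$ for $2\leq m\leq r-1$. Write $d_-=P_{m-1}-P_m$ and $d_+=P_m-P_{m+1}$. By \eqref{eq:z}, the assumption gives
	\begin{equation*}
		z_m\geq\frac{P_m-a}{P_m-b+2d_-},
	\end{equation*}
	while the conclusion is equivalent to $(P_m-b)z_m\geq P_m-a-2d_+$. It therefore suffices to show that
	\begin{equation*}
		(P_m-a)(P_m-b)\geq(P_m-a-2d_+)(P_m-b+2d_-),
	\end{equation*}
	that is, $(P_m-a)/d_+-(P_m-b)/d_-\leq2$. Let $t=\mu_m/s_m$. Then $\mu_{m+1}/s_{m+1}\leq t+1$ and $\mu_{m-1}/s_m=t-1$, so
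	\begin{align*}
		\frac{P_m-a}{d_+}-\frac{P_m-b}{d_-}&=\frac{q_m\mu_{m+1}}{\lambda s_{m+1}}-\frac{p_m\mu_{m-1}}{\lambda s_m}\\
		&\leq\frac{q_m(t+1)-p_m(t-1)}\lambda=2+\frac{\mu_m}\lambda(\delta t-a-b).
	\end{align*}
	Finally, $\mu_k/s_k$ increases with $k$ and $\delta=bs_{r+1}/\mu_{r+1}$. Hence $\delta t\leq b$, and the claim follows.
\end{proof}

We now construct the ladder. Start with $T_1=Xf\in\Omega_1$. Given $T_m\in\Omega_m$ with $1\leq m\leq r$, choose $U_m,V_m\in\Omega_m$ such that
\begin{equation}\label{eq:split}
	U_m+V_m=T_m,\qquad\alpha_m(D^*D-q_m)U_m+\beta_m(D^*D-p_m)V_m=0,
\end{equation}
and define
\begin{equation}\label{eq:next}
	\psi_m=\alpha_mU_m+\beta_mV_m,\qquad T_{m+1}=D\psi_m.
\end{equation}
Such a choice is possible. For $m=1$, the second equation in \eqref{eq:split} reads $q_1U_1+p_1V_1=D^*DT_1$, and the system is solved pointwise because $p_1\neq q_1$. For $m\geq2$ we can express $U_m,V_m$ in terms of $T_m,\psi_m$, and the equation becomes
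\begin{equation}\label{eq:resolvent}
	(\beta_m-\alpha_m)D^*D\psi_m+w_{m+1}\psi_m=\delta\mu_m\alpha_m\beta_mT_m.
\end{equation}
By Lemma \ref{lem:weights} and ellipticity, this has a unique smooth solution. At the last level we set $U_{r+1}=T_{r+1}$ and $V_{r+1}=0$. For $1\leq m\leq r+1$, put
\begin{equation*}
	G_m=s_m\bigl(\alpha_m\mathcal A[U_m]+\beta_m\mathcal B[V_m]\bigr)\geq0,\qquad C_m=\varepsilon_m\bigl(\alpha_m\|\tZ U_m\|^2-\beta_m\|\tZ V_m\|^2\bigr).
\end{equation*}

\begin{lemma}\label{lem:chain}
	We have $\sum_{m=1}^{r+1}G_m\leq\sum_{m=1}^{r+1}C_m$.
\end{lemma}
\begin{proof}
	For $1\leq m\leq r+1$, define
	\begin{align*}
		\Phi_m&=\alpha_m\bigl(\|DU_m\|^2-q_m\|U_m\|^2\bigr)-\beta_m\bigl(\|DV_m\|^2-p_m\|V_m\|^2\bigr),\\
		\Psi_m&=\alpha_m\bigl(\|D^*U_m\|^2-q_{m-1}\|U_m\|^2\bigr)-\beta_m\bigl(\|D^*V_m\|^2-p_{m-1}\|V_m\|^2\bigr).
	\end{align*}
	Since $q_{m-1}=q_m+as_m$ and $p_{m-1}=p_m+bs_m$, Lemma \ref{lem:pestov} gives
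	\begin{equation}\label{eq:rung}
		\Psi_m=\Phi_m+G_m-C_m.
	\end{equation}
	At the two ends of the ladder,
	\begin{equation*}
		\Psi_1=\ip{(DD^*-\lambda)T_1}{U_1-V_1}=0,\qquad\Phi_{r+1}=\alpha_{r+1}\|DT_{r+1}\|^2\geq0.
	\end{equation*}
	Summing \eqref{eq:rung} will prove the lemma once we show that $\Psi_{m+1}\leq\Phi_m$ for $1\leq m\leq r$.

	Fix such an $m$, omit the index $m$, and let a prime denote the index $m+1$. By \eqref{eq:split} and \eqref{eq:next},
	\begin{equation*}
		U'+V'=\alpha DU+\beta DV,\qquad D^*U'+D^*V'=\alpha qU+\beta pV.
	\end{equation*}
	Hence there are $E\in\Omega_{m+1}$ and $F\in\Omega_m$ with
	\begin{equation*}
		U'=\alpha DU+E,\quad V'=\beta DV-E,\quad D^*U'=\alpha qU+F,\quad D^*V'=\beta pV-F.
	\end{equation*}
	Using \eqref{eq:weights}, we find
	\begin{align*}
		\alpha'\|D^*U'\|^2&=\alpha q\|U\|^2+2\ip UF+\alpha'\|F\|^2,\\
		\alpha'q\|U'\|^2&=\alpha\|DU\|^2+2\ip{DU}E+\alpha^{-1}\|E\|^2,\\
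		\beta'\|D^*V'\|^2&=\beta p\|V\|^2-2\ip VF+\beta'\|F\|^2,\\
		\beta'p\|V'\|^2&=\beta\|DV\|^2-2\ip{DV}E+\beta^{-1}\|E\|^2.
	\end{align*}
	For $m=r$, the last two equations hold because $p=0$, $V'=0$, $F=0$, and $E=\beta DV$, so that both sides vanish. It follows that
	\begin{equation*}
		\Psi'=-\Phi+2\bigl(\ip TF-\ip{DT}E\bigr)-(\beta'-\alpha')\|F\|^2-(\alpha^{-1}-\beta^{-1})\|E\|^2.
	\end{equation*}
	The definitions of $E$ and $F$, followed by \eqref{eq:split}, give
	\begin{align*}
		\ip TF-\ip{DT}E&=\ip{T}{\alpha(D^*D-q)U}\\
		&=\ip U{\alpha(D^*D-q)U}-\ip V{\beta(D^*D-p)V}=\Phi.
	\end{align*}
	Since $\alpha\leq\beta$ and $\alpha'\leq\beta'$, we conclude that $\Psi'\leq\Phi$.
\end{proof}

The terms $C_m$ will be controlled with the multipliers
\begin{equation*}
	y_2=y_3=1,\qquad y_4=\frac78,\qquad y_5=\frac45,\qquad y_m=\frac34\quad(m\geq6),
\end{equation*}
which are independent of $n$ and $r$. For $m\geq2$, set $\rho_m=\nu_{m-1}/s_m$. Set also $\gamma_2=\frac14$ and $\gamma_m=\frac12$ for $m\geq3$. By Lemma \ref{lem:weights}, $h_{m-1}/4\leq\gamma_m$ for $2\leq m\leq r+1$.

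\begin{lemma}\label{lem:positive}
	For every $m\geq2$, the quadratic form
	\begin{equation*}
		Q_m(t,u)=\bigl((\rho_m+1)y_m-1-\gamma_my_m^2\bigr)t^2-2\rho_my_{m+1}tu+\bigl(\rho_my_{m+1}+1-\tfrac12y_{m+1}^2\bigr)u^2
	\end{equation*}
	is positive definite.
\end{lemma}
\begin{proof}
	Let $\theta=1-\frac12y_{m+1}^2>0$. The coefficient of $u^2$ is positive, and
	\begin{equation*}
		\frac{\rho_m^2y_{m+1}^2}{\rho_my_{m+1}+\theta}=\rho_my_{m+1}-\theta+\frac{\theta^2}{\rho_my_{m+1}+\theta}.
	\end{equation*}
	Thus the determinant is positive exactly when
	\begin{equation}\label{eq:numerical}
		\rho_m(y_m-y_{m+1})+y_m-\gamma_my_m^2-\tfrac12y_{m+1}^2>\frac{\theta^2}{\rho_my_{m+1}+\theta}.
	\end{equation}
	The left side is nondecreasing in $\rho_m$ and the right side is decreasing. Since $n\geq3$,
	\begin{equation*}
		\rho_m=\frac{m(m+n-3)}{2m+n-2}\geq\frac{m^2}{2m+1}.
	\end{equation*}
	Substitution gives the following bounds for the two sides of \eqref{eq:numerical}.
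	\begin{equation*}
		\begin{array}{l|ccccc}
			m&2&3&4&5&\geq6\\ \hline
			\rho_m\geq&4/5&9/7&16/9&25/11&36/13\\
			\theta=&1/2&79/128&17/25&23/32&23/32\\
			\text{left side}\geq&0.250&0.277&0.305&0.312&0.187\\
			\text{right side}\leq&0.193&0.219&0.220&0.214&0.185
		\end{array}
	\end{equation*}
	Hence \eqref{eq:numerical} holds in every case.
\end{proof}

\begin{lemma}\label{lem:hardy}
	We have $C_m=G_m=0$ for $1\leq m\leq r+1$.
\end{lemma}
\begin{proof}
	Put
	\begin{equation*}
		\xi_m=\tZ T_m\quad(1\leq m\leq r+1),\qquad\eta_m=\frac{\tZ\psi_m}{\sqrt{\alpha_m\beta_m}}\quad(1\leq m\leq r),\qquad\eta_{r+1}=0.
	\end{equation*}
	Since $\psi_1=T_1=Xf$, Lemma \ref{lem:decomposition} gives $\xi_1=\eta_1=0$. In particular $\tZ U_1=-\tZ V_1$, so $C_1=0$. For $2\leq m\leq r$, substitute
	\begin{equation*}
		U_m=\frac{\beta_mT_m-\psi_m}{\beta_m-\alpha_m},\qquad V_m=\frac{\psi_m-\alpha_mT_m}{\beta_m-\alpha_m}
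	\end{equation*}
	into the definition of $C_m$. By \eqref{eq:w}, which also covers the last level, we get
	\begin{equation}\label{eq:C}
		C_m=\frac{\varepsilon_m}{w_m}\bigl(\|\xi_m\|^2-\|\eta_m\|^2\bigr)\qquad(2\leq m\leq r+1).
	\end{equation}

	For $1\leq m\leq r$, Lemma \ref{lem:transport} with $\psi=\psi_m$ and $S=T_{m+1}$ gives
	\begin{equation}\label{eq:recursion}
		\|\xi_{m+1}\|^2=I_m-c_m\ip{J\tg\psi_m}{\xi_{m+1}}-c_m'\sqrt{\alpha_m\beta_m}\,\ip{J\tg T_{m+1}}{\eta_m},
	\end{equation}
	where $I_m=\ip{\tZ\psi_m}{\tZ D^*D\psi_m}$. We have $I_1=0$. For $2\leq m\leq r$, equation \eqref{eq:resolvent} and Lemma \ref{lem:weights} give
	\begin{equation}\label{eq:I}
		\frac{I_m}{w_{m+1}}=\frac1{w_m}\left(h_m\sqrt{\frac{\alpha_m}{\beta_m}}\,\ip{\xi_m}{\eta_m}-\|\eta_m\|^2\right)\leq\frac{2\|\xi_m\|\|\eta_m\|-\|\eta_m\|^2}{w_m}.
	\end{equation}

	Let $\sigma_m=y_m/(\nu_{m-1}w_m)$ for $2\leq m\leq r+1$. Multiply \eqref{eq:recursion} by $\sigma_{m+1}$, sum over $m$, and group the curvature terms by level:
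	\begin{equation}\label{eq:sum}
		\sum_{m=2}^{r+1}\sigma_m\|\xi_m\|^2=\sum_{m=2}^r\sigma_{m+1}I_m+\sum_{m=1}^{r+1}2s_m\left(\ip{J\tg T_m}{W_m^-}+\ip{J\tg\psi_m}{W_m^+}\right).
	\end{equation}
	Here $\psi_{r+1}=\alpha_{r+1}T_{r+1}$, $W_1^-=W_{r+1}^+=0$, and, for $1\leq m\leq r$,
	\begin{equation*}
		W_m^+=-\frac{\sigma_{m+1}c_m}{2s_m}\,\xi_{m+1}\in\Lambda_{m+1},\qquad W_{m+1}^-=-\frac{\sigma_{m+1}c_m'\sqrt{\alpha_m\beta_m}}{2s_{m+1}}\,\eta_m\in\Lambda_m.
	\end{equation*}
	By Lemma \ref{lem:defect}, the $m$-th term of the last sum in \eqref{eq:sum} is at most
	\begin{equation*}
		G_m+s_m\delta\alpha_m^{-1}\|W_m^-\|^2+s_m\delta\beta_m\|W_m^+\|^2.
	\end{equation*}
	We evaluate these norms by \eqref{eq:c} and \eqref{eq:weights}--\eqref{eq:h}. For $1\leq m\leq r$,
	\begin{equation*}
		s_m\delta\beta_m\|W_m^+\|^2=\frac{\varepsilon_{m+1}}{w_{m+1}}\,\frac{h_m}4\,y_{m+1}^2\|\xi_{m+1}\|^2\leq\frac{\varepsilon_{m+1}}{w_{m+1}}\,\gamma_{m+1}y_{m+1}^2\|\xi_{m+1}\|^2.
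	\end{equation*}
	Next, $W_2^-=0$, and for $2\leq m\leq r$,
	\begin{align*}
		\frac{s_{m+1}\delta}{\alpha_{m+1}}\|W_{m+1}^-\|^2&=\frac{\varepsilon_my_{m+1}^2\,\delta\mu_m\alpha_m^2\beta_mq_m}{4w_{m+1}^2}\|\eta_m\|^2\\
		&=\frac{\varepsilon_m}{w_m}\,\frac{\alpha_m}{\beta_m}\,\frac{h_m(h_m-1)}4\,y_{m+1}^2\|\eta_m\|^2\leq\frac{\varepsilon_m}{w_m}\,\frac{y_{m+1}^2}2\|\eta_m\|^2.
	\end{align*}
	Insert these bounds and \eqref{eq:I} into \eqref{eq:sum}, and estimate $\sum G_m$ by Lemma \ref{lem:chain} and \eqref{eq:C}. Since $1/\nu_{m-1}=\varepsilon_m(\rho_m+1)$ and $1/\nu_m=\varepsilon_m\rho_m$, the result is
	\begin{equation*}
		\sum_{m=2}^{r+1}\frac{\varepsilon_m}{w_m}\,Q_m\bigl(\|\xi_m\|,\|\eta_m\|\bigr)\leq0.
	\end{equation*}
	By Lemma \ref{lem:positive}, all $\xi_m$ and $\eta_m$ vanish. Hence all $C_m$ vanish by \eqref{eq:C}, and all $G_m$ vanish by Lemma \ref{lem:chain}.
\end{proof}

Only the vanishing of $G_1$ will be used.

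\begin{proposition}\label{prop:splitting}
	There are smooth vector fields $U,V$ with $\nabla f=U+V$ such that every plane containing a nonzero value of $U$ has curvature $a$, and every plane containing a nonzero value of $V$ has curvature $b$. In particular, at each point at most one of $U,V$ is nonzero.
\end{proposition}
\begin{proof}
	Write $U_1(v)=g(U,v)$ and $V_1(v)=g(V,v)$. Then $U+V=\nabla f$, and $\vg U_1$ is the component of $U$ orthogonal to $v$. The integrands of $\mathcal A[U_1]$ and $\mathcal B[V_1]$ are nonnegative, so $G_1=0$ makes them vanish identically. This is the first assertion. The second follows because $a\neq b$ and any two vectors lie in a common plane.
\end{proof}

For the equality case with a single eigenfunction, we need a theorem on nullity distributions. For $c\in\R$, let
\begin{equation*}
	B_c(Y,W)v=R(Y,W)v-c\bigl(g(W,v)Y-g(Y,v)W\bigr),\qquad\mathcal N_c=\{W:B_c(W,\cdot)=0\}.
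\end{equation*}

\begin{theorem}[Maltz {\cite[Theorem 1]{Maltz}}]\label{thm:maltz}
	Let $M$ be complete, and let $O$ be the open set on which $\dim\mathcal N_c$ takes its minimum value. If that value is positive, then $\mathcal N_c|_O$ is tangent to a smooth foliation whose leaves are complete and totally geodesic.
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:spectral}}]
	For $n=2$, part \eqref{item:rigid} is \cite[Proposition 4.2]{DGL}, applied on the universal cover $S^2$ after rescaling so that $\lambda=2$. Let $n\geq3$, and take $f,a,b,U,V$ as in Proposition \ref{prop:splitting}.

	We first show that $U\equiv0$ or $V\equiv0$. On the open set $\{U\neq0\}$ we have $U=\nabla f$, and hence $\nabla\operatorname{div}U=-\lambda U$. This equation holds trivially in the interior of $\{U=0\}$, so by continuity it holds on $M$. Thus $\varphi=\operatorname{div}U$ satisfies $-\Delta_g\varphi=\lambda\varphi$. If $V\not\equiv0$, then $\varphi$ vanishes on the nonempty open set $\{V\neq0\}$. Unique continuation \cite{Aronszajn} gives $\varphi\equiv0$, so $U\equiv0$.

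	Consequently there is $c\in\{a,b\}$ such that $g(B_c(\nabla f,v)v,\nabla f)=0$ for all $v$. The quadratic form $W\mapsto g(B_c(W,v)v,W)$ is semidefinite, so $B_c(\nabla f,v)v=0$ for all $v$. The trilinear form $g(B_c(\nabla f,\cdot)\cdot,\cdot)$ is therefore totally skew-symmetric, and it vanishes by the first Bianchi identity. Thus $\nabla f\in\mathcal N_c$ everywhere.

	Suppose that $B_c\not\equiv0$. We use the splitting-tensor argument of Ferus \cite{Ferus}. On the set $O$ of Theorem \ref{thm:maltz} we have $\mathcal N_c^\perp\neq0$. By unique continuation, $\nabla f\neq0$ at some point $o\in O$, so the theorem applies. The geodesic $\zeta$ starting at $o$ in the direction of $\nabla f$, with unit speed, stays in one leaf for all time. Define an endomorphism $K(t)$ of $\mathcal N_c^\perp$ along $\zeta$ by $KY=-(\nabla_YW)^\perp$, where $W$ is any local section of $\mathcal N_c$ extending $\zeta'$. The bundle $\mathcal N_c^\perp$ is parallel along $\zeta$, and the $\mathcal N_c^\perp$-component of $R(Y,\zeta')\zeta'=cY$ gives the Riccati equation
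	\begin{equation*}
		K'=K^2+c\Id.
	\end{equation*}
	Since $\nabla f$ is a section of $\mathcal N_c$, the operator $K(0)$ is a multiple of the Hessian of $f$ restricted to $\mathcal N_c^\perp$. It is therefore symmetric and has an eigenvector $e$ with real eigenvalue $k_0$. Extend $e$ by parallel transport, and let $k$ solve $k'=k^2+c$ with $k(0)=k_0$. Then $((K-k)e)'=(K+k)(K-k)e$, so $Ke=ke$ as long as $k$ is defined. But $c>0$, so $k$ blows up in finite time, whereas $K$ is smooth on $\R$. This contradiction shows that $\sec_g\equiv c$ and proves \eqref{item:rigid}.

	For \eqref{item:bands}, now with the constants $a,b$ of that statement, let $\lambda>0$ be an eigenvalue. Lichnerowicz's estimate \cite{Lichnerowicz} gives $\lambda\geq a\mu_1$, so $a\mu_r\leq\lambda<a\mu_{r+1}$ for some $r\geq1$. If $\lambda>b\mu_r$, then $\lambda/\mu_{r+1}<\sec_g<\lambda/\mu_r$, contrary to \eqref{item:rigid}. Hence $\lambda\in[a\mu_r,b\mu_r]$.
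\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We use Takahashi's characterization of minimal immersions.

\begin{lemma}[{\cite[Theorem 3]{Takahashi}}]\label{lem:takahashi}
	An isometric immersion $x$ of $(M^n,g)$ into a round sphere of curvature $\tau$ centered at the origin is minimal if and only if $-\Delta_gx=n\tau x$.
\end{lemma}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
	By Lemma \ref{lem:takahashi}, $n$ is an eigenvalue of $-\Delta_g$. Theorem \ref{thm:spectral}\,\eqref{item:rigid} with $\lambda=n$ gives $\sec_g\equiv\kappa_k$ for $k=r$ or $k=r+1$. The universal cover of $M$ is then the round sphere of curvature $\kappa_k$. On this sphere, the eigenspace of $n=\kappa_k\mu_k$ consists of the spherical harmonics of degree $k$.
\end{proof}

\begin{remark}
	For $n\geq3$, Theorem \ref{thm:main} follows from Proposition \ref{prop:splitting} alone, without unique continuation or Theorem \ref{thm:maltz}. Every tangent vector is the gradient, at its base point, of a linear combination of the components of $x$. Hence the planes containing a given nonzero vector all have the same curvature, which is $\kappa_r$ or $\kappa_{r+1}$. Any two vectors lie in a common plane, so this value depends only on the point, and it is constant by continuity.
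\end{remark}

The next two examples use Berger spheres. Let $g_t$ be obtained from the unit round metric on $S^n\subset\C^{(n+1)/2}$, $n$ odd, by multiplying the length of the Hopf fibers by $t$. Its sectional curvatures range between $t^2$ and $4-3t^2$, and its Ricci eigenvalues are $(n-1)t^2$ and $n+1-2t^2$. A harmonic polynomial of bidegree $(i,j)$ restricts to an eigenfunction with eigenvalue $\mu_{i+j}+(t^{-2}-1)(i-j)^2$.

\begin{remark}\label{rem:adjacent}
	Two adjacent intervals cannot be merged in Theorem \ref{thm:main}. Take $n=3$, $(i,j)=(31,8)$, and $t^2=529/535$, so that the eigenvalue is $1605$. An $L^2$-orthonormal basis of the polynomials of this bidegree gives, after scaling, a $U(2)$-equivariant map $x\colon S^3\to\Sph^{79}$ with $|dx|^2=1605$. A unit vector tangent to the Hopf fiber contributes $23^2/t^2=535$ to this sum. By equivariance, $x$ therefore induces the metric $535g_t$, and it is minimal by Lemma \ref{lem:takahashi}. Its sectional curvatures fill the interval $[529/535^2,553/535^2]$, which lies in $(\kappa_{40},\kappa_{38})$.
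\end{remark}

\begin{remark}\label{rem:ricci}
	The lower bound in Theorem \ref{thm:spectral}\,\eqref{item:rigid} cannot be replaced by $\Ric_g\geq(n-1)\lambda\mu_{r+1}^{-1}g$. Take $n=5$, $(i,j)=(5,0)$, and $t^2=10/9$. Then $\lambda=85/2$, $\mu_4=32$, and $\mu_5=45$. The nonround metric $g_t$ satisfies
	\begin{equation*}
		\sec_{g_t}\leq\frac{10}9<\frac\lambda{\mu_4},\qquad\Ric_{g_t}\geq\frac{34}9g_t=\frac{4\lambda}{\mu_5}g_t.
	\end{equation*}
	For the related failure of ordered eigenvalue comparison under a Ricci lower bound, see \cite{Aryan,LinWangXu}.
\end{remark}

\section{Proof of Theorem \ref{thm:pmc}}\label{sec:pmc}

The reduction to the minimal case under positive curvature is classical; see Yau \cite{Yau}. We include it because it follows quickly from Lemma \ref{lem:pestov}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:pmc}}]
	Since $\mathbf H$ is parallel, $|\mathbf H|$ is constant. The symmetric tensor
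	\begin{equation*}
		h(Y,W)=\ip{A(Y,W)}{\mathbf H}_{\R^{N+1}}-|\mathbf H|^2g(Y,W)
	\end{equation*}
	is trace-free, and by the Codazzi equation $\nabla h$ is totally symmetric and trace-free. Thus $T(v)=h(v,v)$ belongs to $\Omega_2$ and satisfies $X_-T=0$ and $\hg T=\frac13\vg XT$. Hence $D^*T=0$ and $ZT=0$. Lemma \ref{lem:pestov} gives
	\begin{equation*}
		0=\|DT\|^2+s_2\ip{J\tg T}{\tg T},
	\end{equation*}
	so $h=0$ because the curvature is positive.

	The Weingarten formula now gives $d\mathbf H=-|\mathbf H|^2dx$. The map $\bar x=(x-\mathbf H)/\tau$ therefore satisfies
	\begin{equation*}
		d\bar x=dx,\qquad|\bar x|^2=\tau^{-1},\qquad-\Delta_g\bar x=n(x-\mathbf H)=n\tau\bar x.
	\end{equation*}
	The vector $x-\bar x$ is constant and orthogonal to $\bar x$, and it vanishes only if $\mathbf H=0$. So $x$ takes values in a totally umbilic sphere of curvature $\tau$ in $\Sph^N$, and it is minimal there by Lemma \ref{lem:takahashi}. Finally, Theorem \ref{thm:spectral}\,\eqref{item:rigid} with $\lambda=n\tau$ shows that $\sec_g\equiv\tau\kappa_r$ or $\sec_g\equiv\tau\kappa_{r+1}$.
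\end{proof}

The eigenfunction in Remark \ref{rem:ricci} does not come from a minimal immersion. The following common extension of Theorem \ref{thm:main} and \cite[Theorem 1.5]{DGL} is therefore not excluded, and we leave it open.

\begin{problem}
	Let $n\geq3$ and $r\geq1$. Must a closed minimal submanifold $M^n$ of $\Sph^N$ with $\Ric_g\geq(n-1)\kappa_{r+1}g$ and $\sec_g\leq\kappa_r$ have constant sectional curvature?
\end{problem}

\end{document}
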